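\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}

\begin{document}

\begin{center}
{\bf\Large Boundary Correlations and Nearly Linear Time Sampling of\\[1mm]
Frustrated Ising Models up to the Critical Coupling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We construct an exact sampler, with expected running time $n(\log n)^{O(1)}$, for the Ising model on a square of $n$ sites. The couplings may have arbitrary signs and arbitrary moduli up to and including the critical value of the square lattice ferromagnet. The boundary spins may also have arbitrary signs. The same construction gives the logarithm of the partition function within $\vep$ in deterministic time $n(\log (n/\vep))^{O(1)}$. Both bounds include the cost of numerical precision. The main step is to show that the matrix of spin correlations between a boundary arc and its complement has polylogarithmic numerical rank, in spite of frustration. We deduce this from a mixing inequality for signed couplings and the Pfaffian structure of boundary correlations.
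\end{abstract}

\section{Introduction}

How fast one can draw an equilibrium configuration of a spin system near its critical point is an old question. For the planar Ising model there is an algebraic approach. The partition function is a Pfaffian of a sparse matrix, and nested dissection \cite{LRT} evaluates it with $O(n^{3/2})$ arithmetic operations. Wilson \cite{Wilson} turned this into a sampler for planar matchings. Thomas and Middleton \cite{TM09,TM13} developed the method for spin glasses, and Likhosherstov, Maximov and Chertkov \cite{LMC} extended it to $K_{33}$-free graphs. Fast matrix multiplication lowers the cost of the elimination to $n^{\omega/2+o(1)}$ arithmetic operations \cite{MS}. A sampler based on the Kac--Ward formula was given recently in \cite{Liu}.

For ferromagnets there are also probabilistic methods. They give polynomial time on every graph \cite{JS,RW}; see \cite{FGZ} for recent progress. Lubetzky and Sly \cite{LS} proved that the Glauber dynamics of the critical square lattice model mixes in polynomial time. Miao \cite{Miao} obtained a nearly linear time sampler at the tree uniqueness threshold. For degree four this threshold is $\tanh J=1/3$, whereas the critical point of the square lattice is $\tanh\beta_c=\sqrt2-1$. All these results use the positivity of the couplings.

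Our aim is to reach nearly linear time on the square lattice with no assumption on the signs, in the whole range
\[
-\beta_c\le J_e\le\beta_c .
\]
We give an exact sampler with expected time $n(\log n)^{O(1)}$ and a deterministic algorithm of the same complexity for the free energy (Theorem \ref{main}). The range contains every realization of the $\pm J$ model at $\beta\le\beta_c$. It contains the critical model with any set of bonds reversed, weakened or removed, and with any pattern of boundary spins. If all $|J_e|$ stay a fixed distance below $\beta_c$, correlations decay exponentially and one can work in small windows, at a cost which diverges as that distance shrinks. Our bound is uniform and holds at $\beta_c$ itself.

The expensive part of nested dissection is the linear algebra with dense matrices indexed by the boundary of a rectangle. We take these to be the matrices of boundary spin correlations, and prove that their off-diagonal blocks have polylogarithmic numerical rank (Theorem \ref{rank}). The proof has two parts. The spins on nested squares form a Markov chain, and we bound the Hilbert--Schmidt norms of its transition operators for arbitrary signs (Proposition \ref{mix}). This controls a matrix of many-spin correlations of size $2^k$. The determinant of that matrix is, up to sign, the $2^{k-1}$-th power of a $k\times k$ minor of two-spin correlations (Lemma \ref{detM}), and this reduces the rank to its logarithm. We then show that the linear systems which glue two rectangles are polynomially well conditioned, whatever spins have been drawn before (Proposition \ref{cond}).

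Several ingredients are known. Combining nested dissection with low rank compression is a standard technique for elliptic equations \cite{Hack,XCGL}. The idea of obtaining the rank bound by iterating over thin shells is due to Bebendorf and Hackbusch \cite{BH}; their argument rests on an energy inequality, which we replace by a mixing inequality. The comparison of a frustrated model with the ferromagnet through random clusters is taken from Newman \cite{Newman}. The exploration we use is a form of disagreement percolation \cite{BM}, and ratio mixing was studied by Alexander \cite{Alex}. The gluing formula is a contraction of matchgate tensors \cite{Bravyi}. We do not treat frustrated couplings with $|J_e|>\beta_c$, and the question of a nearly linear sampler for them is left open.

The sections are arranged in the following way. Section 2 fixes the notation and recalls the Pfaffian formula, the random-cluster representation and the crossing estimates. In Section 3 we prove the rank bound. Section 4 treats the gluing of two rectangles. In Section 5 we describe the algorithm and prove the main theorem. Appendix A derives the two crossing estimates that we need, and Appendix B proves two lemmas of numerical linear algebra.

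\section{Preliminaries}

\subsection{The model}
We use the following notation.
\begin{itemize}
\item $\Lambda=\{1,\dots,L\}^2$ with $L\ge4$, and $n=L^2$. The sup norm on $\Z^2$ is $|\cdot|$.
\item $x_c=\sqrt2-1$. Each edge $e$ of $\Lambda$ has a weight $x_e=\tanh J_e\in[-x_c,x_c]$.
\item A \emph{terminal} $a$ of a rectangle $R\subset\Lambda$ is a half-edge which starts at a vertex $v(a)\in R$ and points out of $R$. The set $\partial R$ of terminals has a counterclockwise cyclic order, and an \emph{arc} is an interval in this order. We write $\sigma_a=\sigma_{v(a)}$ and $\sigma_S=\prod_{a\in S}\sigma_a$.
\item $s_1(B)\ge s_2(B)\ge\cdots$ are the singular values of a matrix $B$, continued by zeros. We write $\|B\|=s_1(B)$, and $B[I,I']$ for a submatrix.
\item The letters $c,c_1,c_2,\dots$ and all implied constants are absolute.
\end{itemize}
Given fields $\theta_a\in[-1,1]$ for $a\in\partial R$, we set
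\begin{equation}\label{Z}
Z(R,\theta)=\sum_{\sigma\in\{\pm1\}^R}\ \prod_{e=uv\subset R}(1+x_e\sigma_u\sigma_v)\prod_{a\in\partial R}(1+\theta_a\sigma_a),
\qquad Z(R)=Z(R,0).
\end{equation}
The Ising measure is proportional to the summand. Fixing the spins just outside $R$ corresponds to $\theta_a=\pm x_e$, and free boundary conditions correspond to $\theta=0$.

Time is measured on a random access machine with words of $O(\log n)$ bits and a source of fair bits. We assume that $k$ binary digits of any input number can be obtained in time $\poly(k)$. This holds in particular for $\pm x_c$.

\subsection{Pieces and boundary correlations}
Starting from $\Lambda$, we cut each rectangle across its longer side into two parts of nearly equal size, until both sides have at most three vertices. The rectangles obtained are called \emph{pieces}. They form a binary tree of depth $O(\log L)$. By induction, both sides of a piece have at least two vertices and their ratio is at most three. Let $d(a,b)$ be the cyclic distance between two terminals of a piece. Considering terminals on equal, adjacent and opposite sides, one finds
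\begin{equation}\label{dist}
\tfrac14 d(a,b)-1\le |v(a)-v(b)|\le d(a,b).
\end{equation}

The \emph{boundary correlation matrix} of $R$ is
\[
\Gamma^R_{ab}=\langle\sigma_a\sigma_b\rangle_R\qquad(a,b\in\partial R),
\]
where $\langle\cdot\rangle_R$ is the expectation with free boundary conditions. After choosing a first terminal, we let $C^R$ be the skew-symmetric matrix with $C^R_{ab}=\Gamma^R_{ab}$ for $a<b$. For a skew-symmetric matrix $A$, we write $\Pf A_S$ for the Pfaffian of $A[S,S]$. It equals $1$ for empty $S$ and $0$ for odd $|S|$.

\begin{thm}[\cite{GBK}]\label{pf}
For every $S\subset\partial R$ one has $\langle\sigma_S\rangle_R=\Pf C^R_S$.
\end{thm}

This is the Pfaffian formula for spins on one face of a planar graph. After clearing denominators it is a polynomial identity in the weights, so it holds for all signs. Two terminals at the same corner are covered by attaching pendant edges of weight $1$.

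We also need the following identity \cite{Stem} for skew-symmetric matrices of equal size:
\begin{equation}\label{pfsum}
\Bigl(\sum_S\Pf A_S\,\Pf B_S\Bigr)^2=\det(1-AB).
\end{equation}
Up to sign, the sum is the Pfaffian of $\left(\begin{smallmatrix}A&1\\-1&-B\end{smallmatrix}\right)$.

\subsection{The random-cluster representation with signs}\label{FK}
Consider an Ising model on a finite graph. We add a ghost vertex with spin $+1$ and regard each field as the weight of an edge to the ghost. Expand every factor as
\[
1+x_e\sigma_u\sigma_v=(1-|x_e|)+2|x_e|\,{\bf 1}[\sigma_u\sigma_v=\sgn x_e],
\]
and call $e$ closed in the first term and open in the second. This gives a joint law of the spins and of the set $\omega$ of open edges \cite{ES,Newman}.

Let $\phi$ be the random-cluster measure with cluster weight $2$ and edge parameters $p_e=2|x_e|/(1+|x_e|)$. It does not depend on the signs. Let $U_x$ be the event that every open cycle contains an even number of negative edges. Summing over the spins shows that $\omega$ has the law $\phi(\,\cdot\mid U_x)$, and that the partition functions satisfy
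\begin{equation}\label{ZU}
Z_x=Z_{|x|}\,\phi(U_x).
\end{equation}
The event $U_x$ is decreasing.

We use the following standard properties of $\phi$ \cite[Chapters 3, 4]{Grim}. Decreasing events are positively correlated (FKG), also after the states of some edges have been fixed. Fixing edges gives a random-cluster measure on the other edges, with a boundary condition. This measure increases stochastically with the fixed states and with the parameters $p_e$. Note that $|x_e|\le x_c$ is equivalent to $p_e\le p_c=\sqrt2/(1+\sqrt2)$.

\subsection{Crossing estimates}
By the \emph{critical measure} we mean the random-cluster measure on a subgraph of $\Z^2$ with cluster weight $2$ and $p_e=p_c$.

\begin{thm}[\cite{DHN}]\label{rsw}
For every $\rho\ge1$ there is $c(\rho)>0$ with the following property. In a rectangle whose sides have ratio between $1/\rho$ and $\rho$, under the critical measure with any boundary condition, the probability of an open crossing from top to bottom lies between $c(\rho)$ and $1-c(\rho)$.
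\end{thm}

\begin{lem}\label{cross}
The following bounds hold for the critical measure with any boundary condition.
\begin{itemize}
\item[(1)] In the annulus $\{r\le|v|\le r+t\}$ with $r\ge1$ and $t\ge8$, the probability that no open path joins the two boundary layers is at least $e^{-c(1+r/t)}$.
\item[(2)] In a piece, the probability that no open path joins a given cyclic interval of boundary vertices to the other boundary vertices is at least $L^{-c}$.
\end{itemize}
\end{lem}
Here paths use only edges of the domain. The lemma is proved in Appendix A.

\section{Boundary Correlation Matrices}
In this section $R$ is a piece, $\mu$ is its Ising measure with free boundary conditions, and $m=|\partial R|$.

\subsection{Ratio mixing}
For $v_0\in R$ let $X_r$ be the restriction of $\sigma$ to $\{v\in R:|v-v_0|=r\}$.

\begin{prop}\label{mix}
For $r\ge1$, $t\ge10$ and all configurations $\alpha,\beta$,
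\[
\mu(X_r=\alpha,\ X_{r+t}=\beta)\le e^{c(1+r/t)}\,\mu(X_r=\alpha)\,\mu(X_{r+t}=\beta).
\]
\end{prop}

\begin{proof}
Let $G$ be the subgraph of $R$ induced on $r<|v-v_0|<r+t$. Let $V_-$ and $V_+$ be its vertices at distance $r+1$ and $r+t-1$ from $v_0$. The configurations $\alpha$ and $\beta$ act as fields on $V_-$ and $V_+$. Write $w(\alpha,\beta)$ for the resulting partition function of $G$. The joint law of $(X_r,X_{r+t})$ has the form $f(\alpha)w(\alpha,\beta)g(\beta)$.

The measure $\phi$ on $G$ with its ghost does not depend on $\alpha$ and $\beta$. For $\bar\omega$ with law $\phi$, let $\cK\supset V_-$ be the set of vertices joined to $V_-$ by $\bar\omega$-open edges of $G$. Let $\cD$ be the event $\cK\cap V_+=\emptyset$. By monotonicity and Lemma \ref{cross}\,(1),
\[
\pi:=\phi(\cD)\ge e^{-c(1+r/t)} .
\]
On $\cD$, let $w_\cK(\beta)$ be the partition function of $G\setminus\cK$ with the fields coming from $\beta$.

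Fix $\alpha,\beta$, and let $(\sigma,\omega)$ have the joint law of Section \ref{FK} on $G$. We couple $\omega$ with $\bar\omega$ edge by edge. At each step we reveal the first unrevealed edge of $G$ with an endpoint already joined to $V_-$ in $\bar\omega$. Suppose that $\omega\le\bar\omega$ on the revealed edges. Since $U_x$ is decreasing, FKG shows that the next edge is open in $\omega$ with at most the probability that $\phi$ assigns given the revealed states of $\omega$. By monotonicity this is at most the corresponding probability for $\bar\omega$. Hence we can keep $\omega\le\bar\omega$ on the revealed edges.

When the exploration stops, all edges between $\cK$ and $G\setminus\cK$ are closed in $\omega$. On $\cD$, and given the exploration, the spins of $G\setminus\cK$ therefore follow the Ising measure with partition function $w_\cK(\beta)$.

Now let $\beta'$ be another configuration. Let $F>0$ be the ratio of the field factors of $\beta'$ to those of $\beta$. It is a function of the spins on $V_+$, and its expectation is $w(\alpha,\beta')/w(\alpha,\beta)$. Keeping only the contribution of $\cD$, we obtain
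\[
\frac{w(\alpha,\beta')}{w(\alpha,\beta)}\ge\E_\phi\Bigl[{\bf 1}_\cD\,\frac{w_\cK(\beta')}{w_\cK(\beta)}\Bigr].
\]
Apply the same bound with $\alpha'$ in place of $\alpha$ and with $\beta,\beta'$ exchanged. Multiplying the two bounds and using the Cauchy--Schwarz inequality gives
\[
w(\alpha,\beta')\,w(\alpha',\beta)\ge\pi^2\,w(\alpha,\beta)\,w(\alpha',\beta').
\]
The joint law of $(X_r,X_{r+t})$ satisfies the same inequality, because the factors $f$ and $g$ cancel. Summation over $\alpha'$ and $\beta'$ proves the proposition.
\end{proof}

\subsection{A determinant identity}
Let $I_0$ and $I_0'$ be sets of $k$ terminals each, lying in two disjoint arcs. Consider the $2^k\times2^k$ matrix
\[
\cM_{S,S'}=\langle\sigma_S\sigma_{S'}\rangle_R\qquad(S\subset I_0,\ S'\subset I_0').
\]

\begin{lem}\label{detM}
With $B=\Gamma^R[I_0,I_0']$ one has $|\det\cM|=|\det B|^{2^{k-1}}$.
\end{lem}

\begin{proof}
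Choose the first terminal so that $I_0$ precedes $I_0'$. Take anticommuting variables $\xi_a$ $(a\in I_0)$ and $\xi'_b$ $(b\in I_0')$. Theorem \ref{pf} says that
\[
\sum_{S,S'}\cM_{S,S'}\,\xi_S\xi'_{S'}
=e^{Q(\xi)}\,\exp\Bigl(\sum_{a,b}B_{ab}\xi_a\xi'_b\Bigr)\,e^{Q'(\xi')},
\]
where $Q$ and $Q'$ are quadratic. Multiplication by $e^Q$ is a unipotent operator on the exterior algebra of the $\xi_a$, and similarly for $e^{Q'}$. These two factors thus do not change the determinant of the coefficient matrix. The coefficient matrix of the middle factor is $\bigoplus_{j=0}^k\pm\bigwedge^jB$. Finally $\det\bigwedge^jB=(\det B)^{\binom{k-1}{j-1}}$ for $j\ge1$, and these exponents add up to $2^{k-1}$.
\end{proof}

\noindent{\it Example.} Let $I_0=\{1,2\}$ and $I_0'=\{3,4\}$. The block of $\cM$ indexed by odd sets is $B$. The block indexed by even sets is
\[
\begin{pmatrix}1&\Gamma_{34}\\ \Gamma_{12}&\Gamma_{12}\Gamma_{34}-\Gamma_{13}\Gamma_{24}+\Gamma_{14}\Gamma_{23}\end{pmatrix},
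\]
with determinant $-\det B$.

\subsection{The rank bound}

\begin{prop}\label{sep}
There is an integer $c_1\ge10$ with the following property. Let $I$ be an arc of $\ell$ terminals, and let $I'$ be an arc at cyclic distance at least $20\ell$ from it. Then for every integer $p\ge1$,
\[
s_{c_1p}\bigl(\Gamma^R[I,I']\bigr)\le4m\,e^{-p/c_1}.
\]
\end{prop}

\begin{proof}
If $\ell<10p$, the matrix has fewer than $c_1p$ rows and there is nothing to prove. Otherwise put $t=\lfloor\ell/p\rfloor\ge10$, and let $v_0$ be the vertex of a terminal in $I$. By \eqref{dist}, the vertices of $I$ are within distance $\ell$ of $v_0$, and those of $I'$ are at distance more than $2\ell$. Hence, with $Y_j=X_{\ell+jt}$, the sequence
\[
(\sigma_a)_{a\in I},\ Y_0,\ Y_1,\ \dots,\ Y_p,\ (\sigma_b)_{b\in I'}
\]
is a Markov chain.

Let $K_j:L^2(Y_j)\to L^2(Y_{j-1})$ be the conditional expectation, which is a contraction. Its squared Hilbert--Schmidt norm is
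\[
\sum_{\alpha,\beta}\frac{\mu(Y_{j-1}=\alpha,\,Y_j=\beta)^2}{\mu(Y_{j-1}=\alpha)\,\mu(Y_j=\beta)}\le e^{c_2p},
\]
by Proposition \ref{mix} and $\ell/t\le2p$. For $i=\lceil e^{(c_2+2)p}\rceil$ this gives $s_i(K_j)\le e^{-p}$. By the inequality $s_{a+b-1}(AB)\le s_a(A)s_b(B)$, the product $K=K_1\cdots K_p$ satisfies
\[
\|K\|\le1,\qquad s_{pi}(K)\le e^{-p^2}.
\]

Choose $c_1$ so large that $k=c_1p$ satisfies $2^{k-1}\ge pi$ for all $p$. Let $I_0\subset I$ and $I_0'\subset I'$ have $k$ elements. By the Markov property,
\[
\cM_{S,S'}=\bigl(\E[\sigma_S\mid Y_0],\ K\,\E[\sigma_{S'}\mid Y_p]\bigr)_{L^2}.
\]
Thus $\cM=A^*KA'$, where $A$ and $A'$ each have $2^k$ columns of norm at most $1$. All singular values of $\cM$ are therefore at most $2^k$, and at least half of them are at most $2^ke^{-p^2}$. Lemma \ref{detM} yields
\[
\bigl|\det\Gamma^R[I_0,I_0']\bigr|\le4^ke^{-p^2}.
\]
The sum of the squares of all $k\times k$ minors of a matrix is at least $s_k^{2k}$, and here there are at most $m^{2k}$ such minors. Hence $s_k\le4m\,e^{-p^2/k}$.
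\end{proof}

\begin{thm}\label{rank}
Let $I$ be an arc of a piece $R$, and let $0<\vep<1$. There is $r=O(\log m\,\log(m/\vep))$ such that
\[
s_{r+1}\bigl(\Gamma^R[I,\partial R\setminus I]\bigr)\le\vep .
\]
\end{thm}

\begin{proof}
Discard the terminals of $I$ at distance less than $20$ from $\partial R\setminus I$. There are at most $40$ of them. Working from both ends of $I$ towards its middle, cut the rest into $O(\log m)$ arcs of geometrically growing lengths, so that each arc is at distance at least $20$ times its length from $\partial R\setminus I$. Apply Proposition \ref{sep} to each of them with $p=\lceil c_1\log(4m^2/\vep)\rceil$. Each group of rows is then within $\vep/m$ of a matrix of rank less than $c_1p$. Adding these approximations and the discarded rows proves the theorem.
\end{proof}

\section{Gluing Two Pieces}

\subsection{The determinant formula}\label{glue}
Let the piece $R$ be cut into $R_1$ and $R_2$. After a rotation we may assume that $R_1$ is on the left. Number the edges between them $e_1,\dots,e_k$ from the top. The edge $e_i$ has weight $x_i$ and consists of two terminals $a_i\in\partial R_1$ and $b_i\in\partial R_2$. We list $T=\partial R_1\sqcup\partial R_2$ in the order
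\begin{equation}\label{list}
O_1,\ a_k,\dots,a_1,\ b_1,\dots,b_k,\ O_2,
\end{equation}
where $O_1$ and $O_2$ are the remaining terminals and each $\partial R_i$ is traversed counterclockwise. Then $O_1,O_2$ is a counterclockwise listing of $\partial R$. From now on $m=|T|$, so that $m=O(\sqrt{|R|})$.

Put $C=C^{R_1}\oplus C^{R_2}$, and let $\langle\cdot\rangle$ be the product of the free measures on $R_1$ and $R_2$. By Theorem \ref{pf}, $\langle\sigma_S\rangle=\Pf C_S$ for all $S\subset T$.

\begin{dfn}
A \emph{state} $(j,\theta)$ of $R$ consists of an integer $0\le j\le k$ and of fields $\theta_a$ on the set $T_j=T\setminus\{a_1,b_1,\dots,a_j,b_j\}$. Each field either satisfies $|\theta_a|\le x_c$, or equals $\pm1$ and is called \emph{hard}. Every vertex carries at most one hard field.
\end{dfn}

A state defines an Ising model on $R$ in which the edges $e_{j+1},\dots,e_k$ are deleted and the fields $\theta$ are applied. Let $\zeta(j,\theta)>0$ be its partition function divided by $Z(R_1)Z(R_2)$. Define a skew-symmetric matrix $W=W(j,\theta)$ on $T$ by
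\[
W_{a_ib_i}=x_i\quad(i\le j),\qquad W_{ab}=\theta_a\theta_b\quad(a<b\ \text{in }T_j),
\]
with all other entries above the diagonal equal to zero.

\begin{prop}\label{detf}
\begin{itemize}
\item[(1)] For every state, $\zeta(j,\theta)^2=\det(1-WC)$.
\item[(2)] For $W=W(k,0)$, the matrix $C^R$ is the restriction of $C(1-WC)^{-1}$ to $O_1\cup O_2$.
\end{itemize}
\end{prop}

\begin{proof}
(1) For $\tau\in\{\pm1\}^T$ put
\[
\Phi(\tau)=\prod_{i\le j}(1+x_i\tau_{a_i}\tau_{b_i})\cdot
\frac12\Bigl(\prod_{a\in T_j}(1+\theta_a\tau_a)+\prod_{a\in T_j}(1-\theta_a\tau_a)\Bigr)\ \ge0 .
\]
Since $\langle\cdot\rangle$ is invariant under the global flip, $\zeta=\langle\Phi(\sigma)\rangle$. We claim that
\begin{equation}\label{Phi}
\Phi(\tau)=\sum_{S\subset T}\Pf W_S\;\tau_S .
\end{equation}
Indeed, $\Pf W_S$ vanishes unless $S\setminus T_j$ is a union of pairs $\{a_i,b_i\}$. These pairs are nested and form a consecutive block of even size in $S$, so they contribute $\prod x_i$ with no sign. The set $S\cap T_j$ contributes $\prod\theta_a$ if its size is even, because the Pfaffian with all upper entries $1$ equals $1$. It contributes zero otherwise. This proves \eqref{Phi}. Hence $\zeta=\sum_S\Pf W_S\Pf C_S$, and \eqref{pfsum} applies.

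(2) Take $a<b$ in $O_1\cup O_2$, and let only $\theta_a$ and $\theta_b$ be nonzero. With $t=\theta_a\theta_b$ we have $\zeta(k,\theta)=\zeta(k,0)(1+t\,\Gamma^R_{ab})$. The matrix $Y=C(1-WC)^{-1}$ is skew-symmetric. Taking the logarithmic derivative of (1) at $t=0$ gives $2\Gamma^R_{ab}=Y_{ab}-Y_{ba}=2Y_{ab}$.
\end{proof}

\subsection{A bound on the inverse}

\begin{prop}\label{cond}
For every state, $\|(1-WC)^{-1}\|\le L^{c}$.
\end{prop}

\begin{proof}
The matrix $N=(1-WC)^{-1}W$ is skew-symmetric, and $(1-WC)^{-1}=1+NC$. Since the entries of $C$ have modulus at most $1$, it suffices to bound the entries of $N$.

Let $a<b$. Differentiating \eqref{pfsum} with respect to the entry $C_{ab}=-C_{ba}$, we get
\[
\zeta N_{ab}=\sum_{S\ni a,b}(-1)^{|S\cap(a,b)|}\,\Pf W_S\,\langle\sigma_{S\setminus\{a,b\}}\rangle ,
\]
where $(a,b)$ is the open interval in the order \eqref{list}. For $A\subset T$ let $\sigma^A\in\{\pm1\}^T$ be obtained from $(\sigma_a)_{a\in T}$ by reversing the coordinates in $A$. By \eqref{Phi}, the right side equals
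\[
\frac14\sum_A\pm\bigl\langle\sigma_a\sigma_b\,\Phi(\sigma^A)\bigr\rangle ,
\]
where $A$ runs over the four intervals $(a,b)$, $[a,b)$, $(a,b]$, $[a,b]$. Put $\zeta^A=\langle\Phi(\sigma^A)\rangle$. As $\Phi\ge0$, it remains to show that
\begin{equation}\label{ratio}
\zeta^A\le L^{c}\,\zeta\qquad\text{for every interval }A .
\end{equation}
The number $\zeta^A$ is the normalized partition function of the model in which every field and every edge $e_i$ changes sign once for each of its terminals in $A$.

Each $A\cap\partial R_i$ is an arc. An end of this arc may separate the two terminals of a corner vertex. At least one of the two carries a field or an edge of modulus at most $x_c$, and we move that terminal to the other side. There are at most four such moves, and each changes $\zeta^A$ by a factor at most $(1+x_c)/(1-x_c)<3$. We may therefore assume that $A\cap\partial R_i$ consists of all terminals of a cyclic interval $V_i$ of boundary vertices of $R_i$.

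Let $\cD_i$ be the event that no open path inside $R_i$ joins $V_i$ to the other boundary vertices of $R_i$, and put $\cD=\cD_1\cap\cD_2$. Given the states of all other edges, the edges of $R_i$ are dominated by the critical measure with wired boundary condition. Lemma \ref{cross}\,(2) thus gives $\phi(\cD)\ge L^{-c}$.

Let $x$ and $x'$ be the weights before and after the change of signs. On $\cD$, reverse all spins joined to $V_i$ by open paths inside $R_i$, for $i=1,2$. This change of variables carries the signs of $x$ to those of $x'$ on every open edge. Hence $U_x\cap\cD=U_{x'}\cap\cD$, and FKG gives
\[
\phi(U_x)\ge\phi(U_{x'}\cap\cD)\ge\phi(U_{x'})\,\phi(\cD).
\]
By \eqref{ZU}, this is \eqref{ratio}.
\end{proof}

\section{The Algorithm}

\subsection{Compressed matrices}

\begin{dfn}
A square matrix on an ordered index set is given in \emph{width $w$} if it is written as a sum of rank one matrices $uv^{T}$, where for each term the vectors $u,v$ are supported in a specified interval, and every index lies in at most $w$ of these intervals.
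\end{dfn}

The next two lemmas are proved in Appendix B.

\begin{lem}\label{lowrank}
Let $B$ have at most $m$ rows and columns, and let its entries be multiples of $2^{-b}$ of modulus at most $2$. Suppose that $s_{r+1}(B)\le\delta<1$, where $r\ge1$. Put $q=r\log_2(2m/\delta)$. With $\poly(q,b)$ operations per entry of $B$, one can find a sum of at most $q$ rank one matrices which differs from $B$ by at most $3\delta$ in each entry. The entries of the factors have $\poly(q)$ binary digits.
\end{lem}

\begin{lem}\label{band}
Let $B$ be an $m\times m$ matrix given in width $w$. Suppose that $\|B^{-1}\|$ and all entries of the factors have modulus at most $H$, where $H\ge2$. Let $0<\delta<1$. In time $m\poly(w,\log(mH/\delta))$ one can compute $\log|\det B|$ within $\delta$, and any given column of $B^{-1}$ within $\delta$.
\end{lem}

\subsection{One gluing step}

\begin{prop}\label{step}
There is a constant $c_3\ge1$ with the following property. Suppose that the entries of $\Gamma^{R_1}$ and $\Gamma^{R_2}$ are known within $\eta\le L^{-2c_3}$, and put $\lambda=\log(1/\eta)$.
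\begin{itemize}
\item[(1)] After a preparation of time $m^2\poly(\lambda)$, one can compute $\log\zeta(j,\theta)$ within $L^{c_3}\eta$ for any given state in time $m\poly(\lambda)$.
\item[(2)] One can compute all entries of $\Gamma^R$ within $L^{c_3}\eta$ in time $m^2\poly(\lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
We keep the matrices $C$ and $W$ of Section \ref{glue}, but rearrange their indices in the order
\begin{equation}\label{fold}
O_1,\ a_k,b_k,\ a_{k-1},b_{k-1},\ \dots,\ a_1,b_1,\ O_2 .
\end{equation}
Bisect this list recursively. Every off-diagonal entry lies in exactly one block $I\times I'$ or $I'\times I$, where $I$ and $I'$ are the two halves of an interval of the bisection. A matrix with zero diagonal whose blocks are sums of $q$ rank one matrices is thereby given in width $O(q\log m)$.

We first compress $C$. An initial segment $P$ of \eqref{fold} meets each $\partial R_i$ in an interval $P_i$ of the order \eqref{list}. Hence, up to signs of columns, $C[P,T\setminus P]$ is the direct sum of the two matrices $\Gamma^{R_i}[P_i,\partial R_i\setminus P_i]$. Each block $C[I,I']$ is a submatrix of such a matrix. By Theorem \ref{rank}, the known approximation of the block has $s_{r+1}\le2m\eta$ for some $r=O(\lambda^2)$. Applying Lemma \ref{lowrank} to all blocks, we obtain in time $m^2\poly(\lambda)$ a matrix $\hat C$ of width $\poly(\lambda)$ with $\|\hat C-C\|=O(m^2\eta)$. This is the preparation.

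Next we consider $W$. Intersect $I$ and $I'$ with the four sets $O_1$, $\{a_i\}$, $\{b_i\}$ and $O_2$. The intersections are disjoint intervals of \eqref{list}. On a product of two of them, the field entries of $W$ are $\pm\theta_a\theta_b$ with a constant sign, where $\theta$ is extended by zero. Moreover, at most one pair $a_i,b_i$ is split between $I$ and $I'$. So $W[I,I']$ is an explicit sum of at most $17$ rank one matrices. Rounding the factors, we obtain in time $m\poly(\lambda)$ a matrix $\hat W$ of width $O(\log m)$ with $\|\hat W-W\|\le\eta$.

Now put
\[
B=\begin{pmatrix}1&-W\\-C&1\end{pmatrix},\qquad
\hat B=\begin{pmatrix}1&-\hat W\\-\hat C&1\end{pmatrix}.
\]
We have $\det B=\det(1-WC)$, and the lower left block of $B^{-1}$ is $C(1-WC)^{-1}$. Proposition \ref{cond} gives $\|B^{-1}\|\le L^{O(1)}$. For $c_3$ large enough it follows that $\|\hat B^{-1}\|\le L^{O(1)}$, and that $\hat B^{-1}$ and $\log|\det\hat B|$ differ from $B^{-1}$ and $\log\det B$ by at most $\frac12L^{c_3}\eta$.

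After interleaving the two copies of the index set, $\hat B$ has width $\poly(\lambda)$. Lemma \ref{band} applies with $\log H=\poly(\lambda)$ and $\delta=\eta$. By Proposition \ref{detf}, one determinant gives (1), and at most $m$ columns of the inverse give (2).
\end{proof}

\subsection{Partition function and exact sampling}

\begin{thm}\label{main}
Let $x_e\in[-x_c,x_c]$ for all edges of $\Lambda$, and let $\theta_a\in[-x_c,x_c]$ for all $a\in\partial\Lambda$.
\begin{itemize}
\item[(1)] For $0<\vep<1$, one can compute $\log Z(\Lambda,\theta)$ within $\vep$ in deterministic time $O(n\log^c(n/\vep))$.
\item[(2)] One can draw a configuration whose law is exactly the Ising measure \eqref{Z} on $\Lambda$ in expected time $O(n\log^cn)$.
\end{itemize}
The constants do not depend on the weights or on the fields.
\end{thm}

\begin{proof}
(1) Let $D=O(\log L)$ be the depth of the tree of pieces, and put
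\[
\eta_d=\frac{\vep}{4n}\,L^{-c_3(d+2)}\qquad(0\le d\le D).
\]
Then $\log(1/\eta_d)=O(\log^2(n/\vep))$. We compute $\Gamma^R$ within $\eta_d$ for every piece $R$ of depth $d$, working upwards. A leaf has at most nine vertices and is handled by direct summation, which also gives $\log Z(R)$ within $\eta_d$. For the other pieces we use Proposition \ref{step}\,(2), and we store the matrix $\hat C$. Pieces of equal depth are disjoint and $m^2=O(|R|)$. Hence
\begin{equation}\label{sum}
\sum_Rm^2=O(n\log L),
\end{equation}
and the total time is $O(n\log^c(n/\vep))$.

For an internal piece we have $Z(R)=Z(R_1)Z(R_2)\zeta(k,0)$, and at the root $Z(\Lambda,\theta)=Z(R_1)Z(R_2)\zeta(k,\theta)$. Thus $\log Z(\Lambda,\theta)$ is a sum of at most $2n$ terms, one for each piece. By Proposition \ref{step}\,(1) each of them is known within $\vep/(4n)$.

(2) We first describe the procedure with exact probabilities. It moves down the tree and starts in the state $(k,\theta)$ of $\Lambda$. We maintain the following invariant: given the spins drawn so far, the unfinished pieces are independent, and each follows the Ising measure of its current state.

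Suppose that $R$ is in a state $(j,\theta)$ with $j\ge1$, and let $u=v(a_j)$ and $v=v(b_j)$. For $s=\pm1$, extend $\theta$ to $\theta^s$ by
\[
\theta^s_{a_j}=s,\qquad\theta^s_{b_j}=x_js .
\]
We have
\[
2\cdot{\bf 1}[\sigma_u=s]\,(1+x_j\sigma_u\sigma_v)=(1+s\sigma_u)(1+x_js\sigma_v).
\]
If $u$ has no hard field, then $(j-1,\theta^\pm)$ are states, and the conditional probability of $\sigma_u=+1$ is
\begin{equation}\label{prob}
p=\frac{\zeta(j-1,\theta^+)}{\zeta(j-1,\theta^+)+\zeta(j-1,\theta^-)} .
\end{equation}
We draw $s$ accordingly and pass to $(j-1,\theta^s)$. If $u$ already has a hard field $s$, nothing is drawn, and we pass to $j-1$ with $\theta_{a_j}=0$ and $\theta_{b_j}=x_js$. In both cases the invariant is preserved.

At $j=0$ the pieces $R_1$ and $R_2$ are independent and carry fields on their terminals, and we continue with each of them. In a leaf we draw the remaining spins one by one, computing their conditional probabilities by direct summation. The output has the Ising law, and there are $n$ draws in total.

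It remains to carry out a draw exactly. We compare $p$ with a uniform variable in $[0,1]$ whose digits are generated when needed. For $h=1,2,\dots$, the computation of part (1) with $\vep=n^{-3h}$, followed by Proposition \ref{step}\,(1), gives an interval of length $O(n^{-3h})$ which is guaranteed to contain $p$. In a leaf such an interval is found directly. We increase $h$ until the comparison is decided.

The computation for $h=1$ is done only once. After that, a draw of the form \eqref{prob} costs $m\poly(\log n)$ at this precision, and a piece needs at most $m$ draws. By \eqref{sum} the total is $O(n\log^cn)$. A given draw needs level $h+1$ with probability $O(n^{-3h})$, and computing that level from the beginning costs $n\poly(h,\log n)$. The expected additional time is therefore at most
\[
n\sum_{h\ge1}O(n^{-3h})\,n\poly(h,\log n)=O(1).\qedhere
\]
\end{proof}

\noindent{\it Remark.} We have not tried to optimize the power of the logarithm, which is large. The critical value $x_c$ enters only through Lemma \ref{cross}. For larger couplings the dominating ferromagnet can be ordered, and then both Proposition \ref{mix} and Proposition \ref{cond} would need a substitute.

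\appendix

\section{Proof of Lemma \ref{cross}}
A \emph{dual path} is a sequence of adjacent faces in which every step crosses a closed edge. If a rectangle has no open crossing in one direction, it has a dual crossing in the other direction. By Theorem \ref{rsw} and conditioning on the outside, every rectangle of bounded aspect ratio in the domain has a dual crossing in a prescribed direction with probability at least a positive constant. Also, every edge is closed with probability at least $1-p_c$. These events are decreasing. By FKG, any $q$ of them occur together with probability at least $e^{-cq}$.

(1) The annulus is the union of four strips of thickness $t$ which overlap in the corner squares. Cover each strip by $O(1+r/t)$ rectangles of size $t\times2t$, so that consecutive ones share a $t\times t$ square. Require a long dual crossing in each rectangle, and dual crossings in both directions in the shared squares and the corner squares. These crossings contain a dual circuit which separates the two boundary layers.

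(2) We may assume that the interval and its complement are nonempty. They are then separated by two boundary edges $e$ and $e'$ of the piece $R$. Choose lattice squares $Q_0\subset Q_1\subset\dots\subset Q_s\subset R$, where $Q_i$ has side length $2^i$, the face $Q_0$ contains $e$, and $s$ is maximal. Put $Q_{s+1}=R$. For $i\le s$ let $H_i$ be the rectangle with the rows of $Q_i$ and the columns of $Q_{i+1}$. All these rectangles have bounded aspect ratio.

Require that $e$ is closed, that each $Q_i$ $(0\le i\le s+1)$ has a vertical dual crossing, and that each $H_i$ has a horizontal one. The crossing of $H_i$ meets every vertical crossing of $Q_i$ and of $Q_{i+1}$. Hence $Q_0$ is joined by a dual path to every vertical dual crossing of $R$. Impose the same requirements for $e'$. We obtain a dual path through $R$ from $e$ to $e'$, which separates the interval from its complement. The number of requirements is $O(\log L)$. \qed

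\section{Proofs of Lemmas \ref{lowrank} and \ref{band}}

\noindent{\it Proof of Lemma \ref{lowrank}.}
Run Gaussian elimination with complete pivoting in exact rational arithmetic, and stop when all remaining entries have modulus at most $2\delta$. Each step subtracts a rank one matrix. Suppose that $k\ge r$ steps are made. Up to sign, the product of the pivots is a $k\times k$ minor of $B$. Therefore
\[
(2\delta)^k<s_1(B)\cdots s_k(B)\le(2m)^r\delta^{k-r},
\]
which gives $k<q$. So there are at most $q$ steps.

Every number that occurs is a ratio of minors of $B$ of order at most $q+1$, and thus has $\poly(q,b)$ digits. The multipliers have modulus at most $1$, so the largest entry at most doubles in each step. All entries of the factors are then at most $2^{q+1}$ in modulus. Rounding them to $\poly(q)$ digits changes the sum by at most $\delta$ in each entry. \qed

\medskip
\noindent{\it Proof of Lemma \ref{band}.}
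We embed the system $By=z$ in a sparse one, a device familiar for semiseparable matrices \cite{CDGLP}. For a term $uv^T$ with interval $[p,q]$, introduce unknowns $f_i,g_i$ $(p\le i\le q)$ and the equations
\[
f_p=v_py_p,\qquad f_i=f_{i-1}+v_iy_i\quad(i>p),\qquad g_q=f_q,\qquad g_i=g_{i+1}\quad(i<q).
\]
They force $g_i=v^Ty$. In the $i$-th equation of $By=z$, replace the contribution of this term by $u_ig_i$.

Order the unknowns and equations by their index $i$. The enlarged matrix $E$ has size at most $m(2w+1)$ and bandwidth $O(w)$. Its block on the new unknowns is unitriangular in a suitable order, and the inverse of this block has entries $0$ and $1$. The corresponding Schur complement is $B$. Consequently $|\det E|=|\det B|$, the matrix $B^{-1}$ is a block of $E^{-1}$, and
\[
\|E\|,\ \|E^{-1}\|\le(mwH)^{O(1)} .
\]

The matrix $A=E^TE$ is positive definite with bandwidth $O(w)$. Forming it, computing its Cholesky factorization and solving one system take $O(mw^3)$ arithmetic operations. We perform them in floating point arithmetic with unit roundoff $\rho$. By the standard error analysis \cite[Chapter 10]{Higham}, the factorization runs to completion if $\rho$ times the condition number of $A$ is below a fixed inverse power of the size. The computed factor and the computed solution are then exact for matrices within $\rho\,(mw)^{O(1)}\|A\|$ of $A$.

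Hence $O(\log(mwH/\delta))$ digits suffice to obtain $\log|\det E|=\frac12\log\det A$, and $E^{-1}z=A^{-1}E^Tz$ for a unit vector $z$, within $\delta$. \qed

\end{document}
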